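\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\erf}{erf}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Front dynamics in the multi-floor TASEP:\\ crystalline motion, $N^{3/4}$ fluctuations and cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the multi-floor TASEP of Baryshnikov and Stolyar: a line of $N$ sites of capacity $c\ge 2$, run by the back-pressure rule, with arrival rate $\alpha$ and departure rate $\beta$. Its state splits into $c$ zones, one per floor. We determine the transient and steady-state dynamics of the fronts between the zones for all $\alpha,\beta>1/2$, where the usual hydrodynamic speed of every front is zero.

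On the time scale $N^2$, from any initial state, the height profile converges to a polygon moving by crystalline curvature: each facet has speed $3/8$ divided by its length. The fronts have Gaussian fluctuations of order $N^{3/4}$. In steady state they converge to an explicit Ornstein--Uhlenbeck process, and at a fixed time they are asymptotically independent normal variables with variance $\frac{\sqrt{2\pi}}{16}(N/c)^{3/2}$. Finally, the whole particle system has total variation cutoff at time $N^2\log N/(6c^2\sin^2\frac{\pi}{2c})$, with a window of order $N^2$ and a Gaussian profile.
\end{abstract}

\section{Introduction}

\subsection{Model and motivations}

The multi-floor generalization of the totally asymmetric simple exclusion process (TASEP) was introduced by Baryshnikov and Stolyar \cite{BS}, as a finite-buffer version of queues in tandem under the back-pressure rule \cite{St}. Site $n\in\{1,\dots,N\}$ holds $Q_n\in\{0,\dots,c\}$ particles, and by convention $Q_0\equiv c$, $Q_{N+1}\equiv 0$. {\em Bond} $n\in\{0,\dots,N\}$ joins sites $n$ and $n+1$. It carries a Poisson bell of rate $\omega_n$, where $\omega_0=\alpha$, $\omega_N=\beta$, and $\omega_n=1$ otherwise. The bells are independent. A ring of bell $n$ moves one particle across the bond if $Q_n>Q_{n+1}$. The case $c=1$ is the open TASEP.

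Read from left to right, the state consists of {\em zones} on floors $c,c-1,\dots,1$, where the sites of zone $m$ hold $m-1$ or $m$ particles. Neighboring zones are separated by {\em fronts}. The theorems of \cite{BS} describe the steady state near the two ends of the system. For the bulk, that paper conjectures that at flux $1/4$ the large zones have equal sizes, and it poses the problem of analyzing the transient and steady-state dynamics of the fronts. We solve this problem for every $c\ge2$ and all $\alpha,\beta\in(1/2,1]$.

In this regime every zone has density $1/2$ on its floor and carries flux $1/4$ to leading order. The Rankine--Hugoniot speed of each front is therefore zero, wherever the front is. What moves the fronts is the next order. An open TASEP of length $L$ in the maximal current phase has flux about $1/4+3/(8L)$ \cite{DEHP}, an instance of the finite-size effect of Krug and Meakin \cite{KM}. Its current has variance of order $L^{-1/2}$ per unit time \cite{DEM}. We show that the zones act as independent systems of this kind, with lengths that change slowly. The resulting law of motion is the crystalline curvature flow of Angenent, Gurtin and Taylor \cite{AG,Tay}. Such flows have been obtained from deterministic lattice schemes (see \cite{CDM}), and an anisotropic curve-shortening flow without facets from the stochastic Ising model \cite{LST}. We are not aware of an earlier derivation of crystalline motion from an interacting particle system.

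For $c=2$ the model is close to the driven annihilation model of Richardson and Evans \cite{RE}. The closest work on fluctuations is that of Schweers, Locher, Sch\"utz and Maass \cite{SLSM}. Using simulations and a phenomenological theory for a different lattice gas, they found that a wall between two maximal current phases is pinned with a width of order $N^{3/4}$. We prove this exponent for the multi-floor TASEP and identify the limit process. As for convergence to steady state, the single-floor system mixes in time $N^{3/2}$, up to at most a logarithmic factor \cite{Sch}, and the TASEP on a circle has no cutoff \cite{SS}. With two or more floors we find cutoff, at a time of order $N^2\log N$.

\subsection{Setup}

Fix $c\ge 2$ and $\alpha,\beta\in(1/2,1]$. As in \cite{BS}, the state space consists of the states with
\begin{equation}\label{eq-state}
Q_k\le Q_n+1\quad\mbox{for all } n<k .
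\end{equation}
This set is invariant and carries the unique stationary distribution. The fronts are
$$
A_m=\max\{n\ge 0~|~Q_k\ge m \mbox{ for all } k\le n\},\qquad m=1,\dots,c-1 .
$$
Thus $Q_n\ge m$ for $n\le A_m$, and $Q_n\le m$ for $n>A_m$. Write $A=(A_1,\dots,A_{c-1})$. With the conventions $A_c=-1$ and $A_0=N+1$, bond $n$ is {\em in zone} $m$ if $A_m<n<A_{m-1}$. In that case $Q_n,Q_{n+1}\in\{m-1,m\}$.

A {\em height function} of $Q$ is a function $h:\{0,\dots,N\}\to\Z$ with $h(n-1)-h(n)=Q_n$. The process $h_t$ is defined by increasing $h(n)$ by one whenever a particle crosses bond $n$. Let
$$
f^m(n)=h(n)+mn,\qquad h^m(n)=h(n)+(m-\tfrac12)n,\qquad H_m(h)=\min_n h^m(n).
$$
Condition \eqref{eq-state} says that each $f^m$ is first non-increasing and then non-decreasing; its minimum is attained at $A_m$. In particular, the maximum of two height functions is a height function.

Let $S=\{1\ge x_1\ge\dots\ge x_{c-1}\ge0\}$. For $x\in S$ put $x_0=1$, $x_c=0$ and $\ell_m(x)=x_{m-1}-x_m$, and let $S_\kappa=\{x\in S~|~\min_m\ell_m(x)\ge\kappa\}$. The {\em corners} of a vector $H\in\R^c$ are $X_m=H_{m+1}-H_m$, $1\le m<c$. When $X\in NS$, the convex polygon
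$$
p_H(n)=\max_{1\le m\le c}\,[H_m-(m-\tfrac12)n]
$$
coincides with its $m$-th line on the {\em facet} $[X_m,X_{m-1}]$, where $X_0=N$ and $X_c=0$. It satisfies
\begin{equation}\label{eq-vee}
p_H(n)+mn\ge \tfrac12(H_m+H_{m+1})+\tfrac12|n-X_m|,
\end{equation}
with equality on facets $m$ and $m+1$. Let $\|\cdot\|$ be the supremum norm. Evaluating at $\lfloor X_m\rfloor$ shows that
\begin{equation}\label{eq-geom}
\|h-p_H\|\le r\quad\Longrightarrow\quad |H_m(h)-H_m|\le r+c,\quad |A_m-X_m|\le 4r+2c .
\end{equation}
Since $H_m(h)$ is concave in $m$, the corners $X(h)$ of $H(h)$ lie in $NS$. They depend only on $Q$, and $h\ge p_{H(h)}$. We call $h$ {\em regular} if $\|h-p_{H(h)}\|\le N^{0.55}$.

Throughout, $\eps=10^{-4}$, $t_*=N^{3/2+\eps}$, $N$ is large, and all times are at most $N^3$. The letter $\kappa$ denotes a fixed positive number, and constants $C$ may depend on $c,\alpha,\beta,\kappa$. An event holds {\em with overwhelming probability} (w.o.p.) if the probability of its complement decays faster than every power of $N$. We intersect polynomially many such events without comment. Their complements contribute negligibly to all moments below, since height increments are bounded by Poisson variables. All estimates are uniform over the initial states and parameters allowed in their statements.

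\subsection{Overview of results and paper structure}

Section~\ref{sec-motion} treats the motion of the fronts. Theorem~\ref{th-flow} gives the crystalline limit from arbitrary initial states, and Theorem~\ref{th-fluct} gives the fluctuations, both out of equilibrium and in steady state. The proofs place each zone between two single-floor systems, on a slightly shorter and a slightly longer interval. The main work is to show that a front cannot leave the gap between the shorter intervals, and that the height function forms a sharp corner there.

In Section~\ref{sec-cutoff} we prove cutoff (Theorem~\ref{th-cutoff}). For this, two copies of the process have to be brought to exactly the same state, although the chain is not reversible and its stationary distribution is not known. We use a gradient estimate (Lemma~\ref{lem-grad}) that rests on a simple feature of the back-pressure rule: a move that is allowed stays allowed until it is made. Section~\ref{sec-discussion} lists some remaining questions.

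\section{Motion of the fronts}\label{sec-motion}

\subsection{Definitions, basic properties and main results}

The crystalline flow is the equation for $\eta\in\R^c$, with corners $x_m=\eta_{m+1}-\eta_m$, given by
\begin{equation}\label{eq-flow}
\dot\eta_m=\frac{3}{8\ell_m(x)} .\qquad\mbox{Hence}\qquad \dot x=F(x),\quad F_m=\frac38\Big(\frac1{\ell_{m+1}}-\frac1{\ell_m}\Big).
\end{equation}
Here $F=-\nabla U$, where $U=-\frac38\sum_m\log\ell_m$ is uniformly convex, with minimum at $x^*_m=1-m/c$. So the derivative $F'$ is symmetric and negative definite, and the flow $x(t)$ contracts Euclidean distances exponentially. A shortest facet does not shrink, so each $S_\kappa$ is invariant.

The flow extends by continuity to initial points on the boundary of $S$. The standard bound $U(x(t))\le U(x^*)+|x(0)-x^*|^2/(2t)$ for convex gradient flows shows that at any time $t>0$ all trajectories lie in some $S_{\kappa(t)}$. The area under the polygon over $[0,1]$ grows at the constant rate $\sum_m\ell_m\dot\eta_m=3c/8$. Area and corners determine $\eta$, so $\eta(t)$ extends continuously as well.

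\begin{thm}\label{th-flow}
Let $\eta(\cdot)$, $x(\cdot)$ solve \eqref{eq-flow} with $\eta(0)=H(h_0)/N$. For any $0<t_1<t_2<\infty$,
$$
\frac1N\sup_{t_1\le t\le t_2}\Big(\big\|h_{tN^2}-\tfrac14tN^2-p_{N\eta(t)}\big\|+\big|A(tN^2)-Nx(t)\big|\Big)\to0
$$
in probability as $N\to\infty$, uniformly over all initial states.
\end{thm}

To describe the fluctuations, put
$$
\sigma^2=\frac{3\sqrt{2\pi}}{64},\qquad \sigma_*^2=\frac{\sqrt{2\pi}}{16}\,c^{-3/2},\qquad
(\Sigma(x)z)_m=\sigma\big(\ell_{m+1}^{-1/4}z_{m+1}-\ell_m^{-1/4}z_m\big),\quad z\in\R^c .
$$
With $B$ a standard Brownian motion in $\R^c$, let
\begin{equation}\label{eq-Z}
dZ=F'(x(t))Z\,dt+\Sigma(x(t))\,dB,\qquad Z(0)=0 .
\end{equation}
Let $K$ be the $(c-1)\times(c-1)$ matrix with $2$ on the diagonal, $-1$ next to it, and $0$ elsewhere. Then
\begin{equation}\label{eq-lin}
F'(x^*)=-\tfrac38c^2K,\qquad \Sigma(x^*)\Sigma(x^*)^{T}=\sigma^2c^{1/2}K=\tfrac34c^2\sigma_*^2K .
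\end{equation}

\begin{thm}\label{th-fluct}
The following limits hold in distribution, uniformly on bounded time intervals.

(i) Suppose the initial states are regular and $X(h_0)/N$ tends to an interior point $x(0)$ of $S$. Let $x^N(\cdot)$ be the flow started at $X(h_0)/N$. Then $N^{-3/4}(A(tN^2)-Nx^N(t))$ converges to the solution of \eqref{eq-Z}.

(ii) In steady state, $N^{-3/4}(A(tN^2)-Nx^*)$ converges to the centered stationary Ornstein--Uhlenbeck process with
$$
\E\, Z(t)Z(0)^T=\sigma_*^2\exp(-\tfrac38c^2Kt),\qquad t\ge0 .
$$
In particular, at a fixed time the fronts are asymptotically independent.
\end{thm}

The proofs are in Sections~\ref{sec-proof-flow} and \ref{sec-proof-fluct}. Part (ii) contains the equal-size prediction of \cite{BS} for these parameters.

\subsection{Coupling constructions}

Unless stated otherwise, all processes use the same bells. The state after a ring is a non-decreasing function of the state before it, both in the variables $Q$ and in the variables $h$. Since the dynamics commutes with adding integers to $h$, the distance $\|h_t-h_t'\|$ between two copies is non-increasing. We refer to this as {\em contraction}.

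For an interval of bonds $I=[a,b]$ of length $L=b-a\ge1$, the {\em single-floor process on $I$} is the TASEP $\xi$ on sites $a+1,\dots,b$ in which bell $a$ fills the first site and bell $b$ empties the last one. Its height function $u:I\to\R$ has increments $u(n)-u(n-1)=\frac12-\xi_n$. A ring of bell $n$ replaces $u(n)$ by $\frac12$ plus the minimum of $u$ over the neighbors of $n$ in $I$. This dynamics is also monotone and contracts $\|\cdot\|$. Monotonicity in the particle variables gives one more fact:
\begin{equation}\label{eq-shift}
\mbox{if $a\le a'$ and $b\le b'$, the relation $\xi^{[a,b]}\le\xi^{[a',b']}$ on common sites is preserved.}
\end{equation}

Fix a floor $m$. An end of $I$ is {\em inner} if it is in zone $m$. The left end is {\em outer} if $a<A_m$ or $a=0$. The right end is {\em outer} if $b>A_{m-1}$ or $b=N$.

\begin{lem}\label{lem-comp}
Consider a ring, and classify the ends of $I$ just before it.

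(i) If both ends are inner, $\max_I(h^m-u)$ does not increase.

(ii) If both ends are outer, $\min_I(h^m-u)$ does not decrease.

(iii) If $a$ is inner and $b$ is outer, the relation $Q\le m-1+\xi$ on the sites of $I$ is preserved.

(iv) If $a$ is outer and $b$ is inner, the relation $Q\ge m-1+\xi$ on the sites of $I$ is preserved.
\end{lem}

{\em Proof.} The values of $h^m-u$ differ by integers, so in (i) and (ii) it suffices to consider a ring at a bond $n$ where the extremum is attained.

(i) We have $Q_n\le m-1+\xi_n$ if $n>a$, and $Q_{n+1}\ge m-1+\xi_{n+1}$ if $n<b$. If $h$ jumps, then $Q_n=m$ and $Q_{n+1}=m-1$, so $u$ jumps too.

(ii) The reverse inequalities hold. If $u$ jumps, then $Q_n\ge m$ when $n>a$, and $Q_{n+1}\le m-1$ when $n<b$. For $n=a$ this excludes $a<A_m$, so $a=0$ and $Q_a=c$. For $n=b$ it excludes $b>A_{m-1}$, so $b=N$ and $Q_{b+1}=0$. In all cases $Q_n>Q_{n+1}$, and $h$ jumps.

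(iii) Rings at interior bonds preserve the order. After a ring at $a$ we have $\xi_{a+1}=1$ and $Q_{a+1}\le m$. After a ring at $b$ we have $Q_b\le m-1$. Statement (iv) follows by exchanging particles and holes. $\Box$

\subsection{Auxiliary lemmas: a single floor}

Let $\pi_I$ and $\phi_I$ be the stationary distribution and the flux of the single-floor process on $I=[a,b]$. Its end rates $\omega_a,\omega_b$ lie in $(1/2,1]$. We use three known results.

\begin{prop}\label{prop-known}
(a) \cite{DEHP} Let $\mathsf s$ be the shift $(\mathsf sv)_i=v_{i+1}$ on $\ell^2(\Z_+)$, and let $\mathsf D=1+\mathsf s$, $\mathsf E=1+\mathsf s^*$, $\mathsf C=\mathsf D+\mathsf E$. Put $W_i=(1/\omega_a-1)^i$, $V_i=(1/\omega_b-1)^i$ and $\mathsf Z_L=\langle W,\mathsf C^LV\rangle$. Then
$$
\pi_I(\xi)=\Big\langle W,\prod_{n=a+1}^b\big(\xi_n\mathsf D+(1-\xi_n)\mathsf E\big)V\Big\rangle\Big/\mathsf Z_L,\qquad \phi_I=\mathsf Z_{L-1}/\mathsf Z_L .
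$$

(b) \cite{DEM} If $\omega_a=\omega_b=1$, then as $t\to\infty$ the ratio $\mathrm{Var}(u_t(a)-u_0(a))/t$ tends to
$$
\Delta_L=\frac32\,\frac{(4L+1)!\,[L!\,(L+2)!]^2}{[(2L+1)!]^3\,(2L+3)!}=\sigma^2L^{-1/2}(1+O(1/L)).
$$

(c) \cite[Theorem 1.1]{Sch} The total variation mixing time of $\xi$ is at most $CL^{3/2}\log(L+1)$.
\end{prop}

\begin{lem}\label{lem-single}
In (i), (ii) and (iv) the single-floor process is stationary.

(i) $\phi_I=\frac14+\frac3{8L}+O(L^{-2})$ and $\E\sum_n\xi_n=L/2+O(1)$.

(ii) W.o.p., for all $n,k\in I$ and $|t-s|\le L$,
$$
|u_t(n)-u_s(k)-(t-s)/4|\le N^\eps(1+|n-k|+|t-s|)^{1/2}.
$$

(iii) W.o.p., all initial configurations lead to the same configuration at time $L^{3/2}N^\eps$.

(iv) W.o.p., for all $n,k\in I$ and $t\le 2L^2N^\eps$,
$$
|u_t(n)-u_0(k)-\phi_It|\le N^{2\eps}(L^{1/2}+t^{1/2}L^{-1/4}).
$$

(v) Let $\tau=\lceil L^{3/2}N^\eps\rceil$. W.o.p., for all initial states, $\max u_\tau\le\min u_0+\tau/4+N^{3\eps}L^{1/2}$.
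\end{lem}

{\em Proof.} (i) We have $(\mathsf C^L)_{ij}=\frac2\pi\int_0^\pi(2+2\cos\theta)^L\sin((i+1)\theta)\sin((j+1)\theta)\,d\theta$. Summing over $i,j$ gives $\mathsf Z_L=\int_0^\pi(2+2\cos\theta)^Lg(\theta)\sin^2\theta\,d\theta$, with $g$ smooth, even and positive. By Laplace's method, $\mathsf Z_L=4^LL^{-3/2}(z_0+z_1/L+O(L^{-2}))$ with $z_0>0$. This gives $\phi_I$.

Next, $\mathsf D-\mathsf E$ is the commutator of $\mathsf C$ with $\mathrm{diag}(0,1,2,\dots)$. So the sum over sites telescopes:
$$
\E\sum_n(2\xi_n-1)=\mathsf Z_L^{-1}\sum_{i,j}(j-i)W_iV_j(\mathsf C^L)_{ij}.
$$
This is bounded, because $(\mathsf C^L)_{ij}\le(i+1)(j+1)(\mathsf C^L)_{00}\le(i+1)(j+1)\mathsf Z_L$.

(ii) Since $\mathsf D,\mathsf E$ have norm $2$, we have $\pi_I(\xi)\le CL^{3/2}2^{-L}$. By Hoeffding's inequality for fair coins, w.o.p.\ every window of length $l$ contains $l/2+O(N^{\eps/2}l^{1/2})$ particles and $l/4+O(N^{\eps/2}l^{1/2})$ pairs $10$. This holds at all times, because the process is stationary and jumps at rate at most $N+1$. The first count gives the case $s=t$.

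For $s<t$, average $u$ over $l=\lceil t-s\rceil$ consecutive bonds containing $n$. By the second count, the average has drift $\frac14+O(N^{\eps/2}l^{-1/2})$. Its martingale part has jumps $1/l$ at rate at most $l$, so w.o.p.\ it changes by $O(N^{\eps/2})$ over $[s,t]$. This proves the claim for integer times, which suffices since heights are monotone in time.

(iii) The processes started empty and full enclose all others. The expected number of sites where they differ is at most $L$ times the total variation distance between their laws. By Proposition~\ref{prop-known}(c) and submultiplicativity, this is smaller than every power of $N$.

(iv) Write $\osc u=\max u-\min u$ and $w=N^\eps(1+L)^{1/2}$. Let $Y_t$ be the gain $u_t(a)-u_0(a)$ of the process started from an alternating configuration. By contraction, the gain from any $u_0$ is within $\osc u_0+1$ of $Y_t$. In particular $\E Y_t=\phi_It+O(w)$.

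As $\xi$ is a finite irreducible chain, the limit $\chi(u)=\lim_t(\E_uu_t(a)-\phi_It)$ exists, and
$$
\mathcal M_t=\chi(u_t)-\chi(u_0)-\phi_It
$$
is a martingale. By contraction $\chi$ is $1$-Lipschitz, so the jumps of $\mathcal M$ are at most $1$. Since $\chi(u)-u(a)$ has mean zero under $\pi_I$, we also get $|\chi(u)-u(a)|\le\osc u+2w$.

Let $Y^1_t\ge Y_t$ be the gain when rings are added to raise both end rates to $1$. In the stationary version of that system $\E\mathcal M_t^2$ is linear in $t$, hence equal to $\Delta_Lt$. By (i), the fluxes of the two systems differ by $O(L^{-2})$. So, for $t\le2L^2N^\eps$,
\begin{equation}\label{eq-var}
\|Y^1_t-\phi_It\|_{L^2}=(\Delta_Lt)^{1/2}+O(w),\qquad \E|Y^1_t-Y_t|=O(w).
\end{equation}
If $\osc u_0\le w$, comparison with a stationary copy gives $\E\osc u_t=O(w)$. Therefore $\E|\mathcal M_t|\le R:=C(w+t^{1/2}L^{-1/4})$, and by Doob's inequality $\mathcal M$ moves by $2R$ within time $t$ with probability at most $1/2$. The stationary process w.o.p.\ keeps $\osc u\le w$. The strong Markov property at the successive moves by $2R$ (the John--Nirenberg argument) then shows that w.o.p.\ there are at most $N^{\eps/2}$ such moves by time $t$. This proves (iv).

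(v) Let $d(y,n)$ be half the least number of nearest-neighbor steps of a path in $I$, from $y$ at time $0$ to $n$ at time $\tau$, that is never at a bond when its bell rings. Induction over the rings gives
$$
u_\tau(n)=\min_y\,[u_0(y)+d(y,n)].
$$
(This is a form of the variational formula of \cite{Sep}; see also \cite{DZ}.) Apply it to the stationary process. By (i) and (iv), w.o.p.\ $\min_yd(y,n)\le\tau/4+CN^{5\eps/2}L^{1/2}$ for all $n$. By time reversal, $d$ has the same law as its transpose. So the same bound holds for $\min_nd(y,n)$, for all $y$, and hence for $\min u_\tau-\min u_0$. Finally, $\osc u_\tau\le w$ by (ii) and (iii). $\Box$

\begin{lem}\label{lem-gauss}
Let $L\ge\kappa N$ and $N^{5/3}\le T\le N^2$. There is a standard normal variable $G$, which is a function of the rings in $I$ during $[0,T]$ and of an independent uniform variable, such that the stationary process satisfies
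$$
\big\|u_T(a)-u_0(a)-\phi_IT-\sigma L^{-1/4}T^{1/2}G\big\|_{L^2}\le N^{-1/36+3\eps}\,T^{1/2}N^{-1/4}.
$$
\end{lem}

{\em Proof.} Let $k=\lceil N^{1/18}\rceil$, $t=T/k$ and $v=t^{1/2}N^{-1/4}$, so that $w/v\le CN^{-1/18+\eps}$. Compare the process with copies restarted from an alternating configuration at the multiples of $t$. This writes the centered gain as a sum of $k$ independent copies of $Y_t-\E Y_t$, plus an error of $L^2$ norm $O(kw)$. Relative to $k^{1/2}v$, this error is $O(N^{-1/36+\eps})$.

By Lemma~\ref{lem-single}(iv), $Y_t$ and $Y_t^1$ are w.o.p.\ within $CN^{2\eps}v$ of $\phi_It$. With \eqref{eq-var} this gives $\E(Y^1_t-Y_t)^2\le CN^{2\eps}vw$. So $Y_t$ has standard deviation $\sigma L^{-1/4}t^{1/2}(1+O(N^{-1/36+2\eps}))$, and its standardized fourth moment $\mu_4$ is at most $CN^{4\eps}$. By Rio's theorem \cite{Rio}, the standardized sum of $k$ i.i.d.\ variables is within $C(\mu_4/k)^{1/2}$ in $L^2$ of a standard normal variable, under the quantile coupling. $\Box$

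\subsection{Auxiliary lemmas: the fronts}

The first lemma says that the bottom of a corner lags behind its sides. For a fixed $m<c$, we compare $f_t=f^m_t$ with
\begin{equation}\label{eq-v}
v_t(n)=\mu+jt+\tfrac12|n-X|,\qquad \mu,X\in\R,\quad j\ge1/4 .
\end{equation}

\begin{lem}\label{lem-corner}
W.o.p., the following holds for all initial states and all $t,r,\mu,j,X$. Let $a\le X\le b$ be bonds with $M=\max(X-a,b-X)\ge N^{1/4}$, and let $s=t-M/5\ge0$. Suppose that $f_s\le v_s+r$ at $a$ and $b$, and that $f_t\ge v_t-r$ at $A_m(t)$. Then $|A_m(t)-X|\le0.9M+4r$.
\end{lem}

{\em Proof.} By \eqref{eq-state}, $f_s\le\Lambda:=\max(f_s(a),f_s(b))$ on $[a,b]$. A jump at an interior bond $n$ requires $f(n-1)+f(n+1)>2f(n)$. So $f(n)$ can pass the level $\Lambda$ only after one of its neighbors has done so. For the midpoint of $[a,b]$ to pass it by time $t$, at least $M/2-1$ consecutive bells must ring in order within time $M/5$. By a Poisson tail bound, w.o.p.\ this happens nowhere. Since $A_m(t)$ minimizes $f_t$,
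$$
\mu+jt+\tfrac12|A_m(t)-X|-r\le\Lambda\le\mu+jt-M/20+M/2+r .\qquad\Box
$$

Given corners $X$ and a margin $M$, put $a_m=\lfloor X_m-M\rfloor$ and $b_m=\lceil X_m+M\rceil$ for $1\le m<c$, with $a_c=b_c=0$ and $a_0=b_0=N$. The shortened and the lengthened facets are
$$
I_m^-=[b_m,a_{m-1}],\qquad I_m^+=[a_m,b_{m-1}].
$$

\begin{lem}\label{lem-conf}
Let $H$ have corners $X\in NS_\kappa$. Let $T\le N^{2-\eps}$,
$$
N^{2\eps}(N^{1/2}+T^{1/2}N^{-1/4})\le r\le N^{3/4},\qquad M=N^\eps r .
$$
Suppose that $h_0\ge p_H-r$ everywhere, and that $h_0\le p_H+r$ on an interval $J\supset[X_{c-1}-\kappa N,X_1+\kappa N]$. Assume one of the following:

(a) $j=1/4$ and $r\ge T/N$;

(b) $j=1/4+3c/(8N)$, $J=[0,N]$ and $r\ge T|X-Nx^*|/N^2$.

\noindent Then w.o.p., for all $t\le T$, every front satisfies $|A_m(t)-X_m|<M$, and $|h_t-p_H-jt|\le Cr$ on each $I_m^-\cap J$.
\end{lem}

{\em Proof.} By Lemma~\ref{lem-single}(i), and since $TM/N^2\le r$, each of the intervals $I=I_m^+$ and $I=I_m^-\cap J$ has $T|\phi_I-j|\le Cr$. Let $\tau$ be the first time at which some $|A_m-X_m|\ge M$. Before $\tau$, the ends of $I_m^+$ are outer and those of $I_m^-\cap J$ are inner. Compare $h^m$ with stationary processes on these intervals, using Lemmas~\ref{lem-comp}(i),(ii) and \ref{lem-single}(iv). For $t\le\min(\tau,T)$, time $\tau$ included, we get
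$$
h_t^m\ge H_m+jt-Cr\ \mbox{ on }I_m^+,\qquad h^m_t\le H_m+jt+Cr\ \mbox{ on }I_m^-\cap J .
$$
In particular $h_t\ge p_H+jt-Cr$ everywhere. If $t\ge(M+1)/5$, then \eqref{eq-vee} and Lemma~\ref{lem-corner}, applied at $a_m$ and $b_m$, give $|A_m(t)-X_m|\le0.9M+Cr<M$. For smaller $t$, bell $\lfloor X_m\rfloor$ has w.o.p.\ rung at most $0.4M$ times, and \eqref{eq-vee} gives $|A_m(t)-X_m|\le0.8M+Cr<M$. Hence $\tau>T$. $\Box$

Iterating Lemma~\ref{lem-corner} makes a corner sharp.

\begin{lem}\label{lem-sharp}
W.o.p., the following holds for all initial states and all $v$ as in \eqref{eq-v} with $j=1/4$. Let $a\le X\le b$, $b-a\le L\le N$ and $r\ge N^{1/4}+N^{3\eps}L^{1/2}$. Suppose that, throughout a time interval of length $L^{3/2}N^{2\eps}$, bond $a$ is in zone $m+1$, bond $b$ is in zone $m$, $f_t\ge v_t-r$ on $[a,b]$, and $f_t\le v_t+r$ at $a$ and $b$. Then at the end of this time interval $f_t\le v_t+Cr$ on $[a,b]$.
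\end{lem}

{\em Proof.} Let $M_k=0.95^k\max(X-a,b-X)$, $a^k=\max(a,\lfloor X-M_k\rfloor)$ and $b^k=\min(b,\lceil X+M_k\rceil)$. Suppose that, from some time on,
\begin{equation}\label{eq-ind}
f_t\le v_t+3r\quad\mbox{on }[a,a^k]\cup[b^k,b].
\end{equation}
This is true for $k=0$. If $M_k\ge300r$, then after a further time $L$ Lemma~\ref{lem-corner} gives
$$
|A_m(t)-X|\le0.9(M_k+1)+12r<M_{k+1}.
$$
From then on $[b^{k+1},b]$ is in zone $m$. On it, $f-v$ equals $h^m-t/4$ up to a constant. Compare $h^m$ with the single-floor process on this interval, started from $h^m$ at the integer time $\lceil t\rceil-\tau$, with $\tau$ as in Lemma~\ref{lem-single}(v). That statement and Lemma~\ref{lem-comp}(i) extend the bound at $b$ to the whole interval, with a loss of at most $r+1$. The same applies to $[a,a^{k+1}]$ and $h^{m+1}$.

So \eqref{eq-ind} holds for $k+1$ after a delay of at most $3L^{3/2}N^\eps$. After $O(\log N)$ steps we have $M_k<300r$. On $[a^k,b^k]$ we then use $f_t\le\max(f_t(a^k),f_t(b^k))$. $\Box$

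\begin{lem}\label{lem-reg}
Let $\tau=N^{3/2+3\eps}$. W.o.p., for all initial states the following holds. If there are intervals $I_1,\dots,I_c$ of length at least $\kappa N$ such that $I_m$ is in zone $m$ throughout $[0,\tau]$, then $h_\tau$ is regular.
\end{lem}

{\em Proof.} We may extend $I_c$ to $0$ and $I_1$ to $N$. Let $H=H(h_{t_*})$ and $n\in I_m$. By Lemma~\ref{lem-comp}(iii),(iv), $Q-m+1$ is below the single-floor process on $[n,N]$ started full, and above the one on $[0,n]$ started empty. By time $t_*$ both agree with stationary processes. Lemma~\ref{lem-single}(ii) then gives $h^m_{t_*}(k)\ge h^m_{t_*}(n)-2N^{1/2+\eps}$ for every $k$. That is, $h^m_{t_*}\le H_m+2N^{1/2+\eps}$ on $I_m$. Since $h_{t_*}\ge p_H$, every point of $I_m$ is within $2N^{1/2+\eps}$ of facet $m$, and its midpoint lies in that facet.

Put $r=N^{1/2+4\eps}$. Apply Lemma~\ref{lem-comp}(i) on $I_m$ and Lemma~\ref{lem-comp}(ii) on $[0,N]$, together with Lemma~\ref{lem-single}(i),(iv). For $t\in[t_*,\tau]$, the function $h^m_t-H_m-(t-t_*)/4$ is at most $r$ on $I_m$ and at least $-r$ everywhere. Lemma~\ref{lem-sharp}, applied between consecutive midpoints with $L=N$, gives $\|h_\tau-p_H-(\tau-t_*)/4\|\le Cr$. Now use \eqref{eq-geom}. $\Box$

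We can now replace the zones by independent single-floor systems. In the setting of Lemma~\ref{lem-conf}, let $u^m$ be the height process on $I_m^-$ with an independent stationary initial configuration. Shift it by a constant so that $u^m_{t_*}(b_m)=h^m_{t_*}(b_m)$. These $c$ processes use disjoint sets of bells. Glue them into
$$
\hat h_t(n)=\begin{cases}u^m_t(n)-(m-\frac12)n,& n\in I_m^-,\\[2pt]
\max\{u^{m+1}_t(a_m)-(m+\frac12)n,\ u_t^m(b_m)-(m-\frac12)n\},& a_m<n<b_m .\end{cases}
$$

\begin{lem}\label{lem-dec}
Assume the hypotheses of Lemma~\ref{lem-conf} with $J=[0,N]$, and put $R=N^\eps M^{1/2}+TM/N^2$.

(i) For each $t\in[t_*,T]$, $\E|H_m(h_t)-\min u_t^m|\le CR$.

(ii) If $M\le N^{0.61}$ and $T\le N^{1.8}$, then for each $t\in[2t_*,T]$ we have $\|h_t-\hat h_t\|\le N^{0.47}$ with probability $1-o(1)$.
\end{lem}

{\em Proof.} (i) Fix $m$. Let $u^+$ be a stationary height process on $I_m^+$, normalized in the same way as $u^m$. Let $\underline\xi$ and $\overline\xi$ be stationary processes on $[a_m,a_{m-1}]$ and $[b_m,b_{m-1}]$. After time $t_*$ they agree w.o.p.\ with the processes started empty and full, respectively. So, by Lemmas~\ref{lem-conf} and \ref{lem-comp}(iii),(iv), w.o.p.\ for all $t\in[t_*,T]$,
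$$
\underline\xi\le Q-m+1\le\overline\xi ,
$$
each inequality holding wherever it is defined. By \eqref{eq-shift}, the configurations of $u^m$ and $u^+$ also lie between $\underline\xi$ and $\overline\xi$ on the sites of $I_m^-$.

Let $D_t$ be the sum of $\overline\xi-\underline\xi$ over these sites, and let $\rho=CN^\eps M^{1/2}$. By Lemma~\ref{lem-single}(i),(ii), $\E|D_t|\le\rho$. The inequalities above and Lemma~\ref{lem-single}(ii) give two facts.

(A) On $I_m^-$, the difference of any two of $h^m_t,u^m_t,u^+_t$ oscillates by at most $D_t$.

(B) On each component of $I_m^+\setminus I_m^-$, the function $u_t^+$ is within $\rho$ of its value at the adjacent end of $I^-_m$, and $h_t^m$ is at least its own value there minus $\rho$.

Use them at time $t_*$, and then apply Lemma~\ref{lem-comp}(i),(ii). For $t\in[t_*,T]$ we obtain
\begin{equation}\label{eq-sand}
h^m_t\le u^m_t+D_{t_*}\ \mbox{ on }I_m^-,\qquad h_t^m\ge u^+_t-D_{t_*}-2\rho\ \mbox{ on }I_m^+ .
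\end{equation}
At $b_m$, the difference of the two bounds has expectation $(\phi_{I_m^-}-\phi_{I^+_m})(t-t_*)+O(\rho)\le CR$. Together with (A), this gives
\begin{equation}\label{eq-close}
\E\max_{I_m^-}\big(|h_t^m-u_t^m|+|h_t^m-u_t^+|\big)\le CR .
\end{equation}
The minimum of $h^m_t$ is attained between $A_m$ and $A_{m-1}$, hence in $I_m^+$. So (i) follows from (B) and \eqref{eq-close}.

(ii) Here $R\le2N^{0.41}$. With probability $1-o(1)$, for all floors, $D_{t_*}$ and the maximum in \eqref{eq-close} are at most $N^{0.46}$. It remains to treat a gap $[a_m,b_m]$. Let $L=2M+2$ and $\tau=L^{3/2}N^{2\eps}\le N^{0.916}$. By \eqref{eq-sand} and Lemma~\ref{lem-single}(ii), for $s\in[t-\tau,t]$ the quantity
$$
h^m_s(n)-u^m_t(b_m)+(t-s)/4
$$
is at least $-CN^{0.46}$ on $[a_m,b_m]$, and at most $CN^{0.46}$ at $b_m$. The same holds with $m+1$ and $a_m$ in place of $m$ and $b_m$. By Lemma~\ref{lem-conf}, the two lines defining $\hat h_t$ cross at $X_m+O(r)$, which is inside the gap. So Lemma~\ref{lem-sharp} applies with $v_s(n)=\hat h_t(n)+mn-(t-s)/4$ and error $CN^{0.46}$. $\Box$

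\subsection{Approximation by a Gaussian process}

\begin{prop}\label{prop-strong}
Let $h_0$ be regular, with $X(h_0)\in NS_\kappa$, and let $\eta(0)=H(h_0)/N$. The process can be coupled with the solution of \eqref{eq-Z} so that, with probability $1-o(1)$, for all $t\le\log^2N$,
$$
|A(tN^2)-Nx(t)-N^{3/4}Z(t)|\le N^{0.725},\qquad \|h_{tN^2}-\tfrac14tN^2-p_{N\eta(t)}\|\le N^{0.76}.
$$
\end{prop}

{\em Proof.} Let $T=N^{5/3}$, $t_i=iT$ and $s_i=t_i+t_*$. We need $O(N^{1/3}\log^2N)$ of these blocks. Let $i^*$ be the first $i$ for which $h_{t_i}$ is not regular or $X(h_{t_i})\notin NS_{\kappa/2}$. Let $\mathcal F_i$ be the history up to $t_i$, including the auxiliary variables of the earlier blocks.

For $i<i^*$, condition on $\mathcal F_i$ and apply Lemmas~\ref{lem-conf}(a) and \ref{lem-dec}(i) from time $t_i$. We take $H=H(h_{t_i})$, horizon $2T$ and $r=2N^{2/3}$, so that $M=2N^{2/3+\eps}$ and $R\le CN^{1/3+2\eps}$. W.o.p., throughout the block,
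\begin{equation}\label{eq-block}
\|h_t-p_H-(t-t_i)/4\|\le CM,\qquad |A(t)-X(h_{t_i})|\le CM,
\end{equation}
and $h_{t_{i+1}}$ is regular by Lemma~\ref{lem-reg}. Up to an error of $L^1$ norm $CR$, the increment $H_m(h_{s_{i+1}})-H_m(h_{s_i})$ equals
$$
\min u^m_{s_{i+1}}-\min u^m_{s_i}=\phi_{I^-_m}T+\sigma|I_m^-|^{-1/4}T^{1/2}G_{i,m}+\zeta_{i,m}.
$$
Here $G_{i,m}$ is given by Lemma~\ref{lem-gauss} for $I_m^-$ and the time interval $[t_i,t_{i+1}]$, and the equation defines $\zeta_{i,m}$.

Given $\mathcal F_i$, the $G_{i,m}$ are independent standard normal variables, and they are $\mathcal F_{i+1}$-measurable. Taking fresh normal variables for $i\ge i^*$, we obtain an i.i.d.\ family. By stationarity $\E(\zeta_{i,m}|\mathcal F_i)=0$. By Lemmas~\ref{lem-gauss} and \ref{lem-single}(iv), $\|\zeta_{i,m}\|_{L^2}\le CN^{5/9+3\eps}$. Since $\zeta_{i,m}$ is $\mathcal F_{i+2}$-measurable, its sums over even and over odd $i<i^*$ are martingales. By Doob's inequality they stay below $N^{13/18+4\eps}\le N^{0.723}$ with probability $1-o(1)$.

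Put $y(t)=X(h_{t_i})/N$ for $t_i\le tN^2<t_{i+1}$. Replacing $|I_m^-|$ by $N\ell_m(y)$, and $\phi_{I_m^-}$ by its expansion, costs another $CR$ per block in $L^1$. All the errors of size $R$ add up to $O(N^{2/3+3\eps})$ in $L^1$. Let $B$ be a Brownian motion with increments $T^{1/2}N^{-1}G_{i,m}$ over the rescaled blocks, completed by independent bridges. Using \eqref{eq-block} within the blocks, we get with probability $1-o(1)$, for $t\le\min(t_{i^*}/N^2,\log^2N)$,
\begin{equation}\label{eq-H}
H_m(h_{tN^2})=H_m(h_0)+\frac{tN^2}4+N\int_0^t\frac{3\,ds}{8\ell_m(y)}+\sigma N^{3/4}\int_0^t\ell_m(y)^{-1/4}dB_m+O(N^{0.723}).
\end{equation}
Taking differences in $m$,
$$
y(t)=x(0)+\int_0^tF(y)\,ds+N^{-1/4}\int_0^t\Sigma(y)\,dB+O(N^{-0.277}).
$$

We use the following elementary bound. If $z(t)=\int_0^tP(s)z(s)\,ds+g(t)$, with $P$ bounded, symmetric and negative semidefinite, then $\frac d{dt}|z-g|\le C|g|$, and so $|z(t)|\le(1+Ct)\sup_{s\le t}|g(s)|$.

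First take $z=y-x$, with $P$ the average of $F'$ over the segment from $x$ to $y$. This gives $|y-x|\le N^{-1/4+\eps}$ with probability $1-o(1)$. As $x(t)\in S_\kappa$, it follows that $t_{i^*}>N^2\log^2N$. With \eqref{eq-H} and \eqref{eq-block}, we get the second claim.

Next take $z=y-x-N^{-1/4}Z$ and $P=F'(x)$. Linearizing $F$, and replacing $\Sigma(y)$ by $\Sigma(x)$, adds $O(N^{-1/2+3\eps})$ to $g$ with probability $1-o(1)$. Hence $N|z|\le CN^{0.723}\log^2N$, and \eqref{eq-block} gives the first claim. $\Box$

\subsection{Proof of Theorem~\ref{th-flow}}\label{sec-proof-flow}

We show that, after a small perturbation, any initial state becomes regular by time $T=N^{5/3}$. Fix a small $\gamma>0$. For a given $h_0$ let $H=H(h_0)$, with corners $X$. Let $H'$ have corners $X'=(1-\gamma)X+\gamma Nx^*\in NS_{\gamma/c}$ and $H'_1=H_1+3c\gamma N$. Then $2c\gamma N\le H'_m-H_m\le4c\gamma N$ for all $m$. The function $\tilde h_0=\max(h_0,\lceil p_{H'}\rceil)$ is a height function, and by contraction
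\begin{equation}\label{eq-raise}
0\le\tilde h_t-h_t\le4c\gamma N+1\quad\mbox{for all }t .
\end{equation}
If $h_0(y)=p_H(y)$ at a bond $y$, then $\tilde h_0=\lceil p_{H'}\rceil$ within distance $2\gamma N$ of $y$, because $h_0-p_H$ is $c$-Lipschitz.

{\em Step 1: an upper bound on growth.} Take the wedge $h_0(n)=c(y-n)^+$. All its corners are at $y$, and $h_0(y)=p_H(y)$. So Lemma~\ref{lem-conf}(a) applies to $\tilde h$ and $H'$, with $\kappa=\gamma/c$ and $r=N^{2/3}$. It bounds the growth of $\tilde h$ at a bond within $2\gamma N$ of $y$. Since heights are $c$-Lipschitz, \eqref{eq-raise} gives $h_t(y)\le t/4+10c\gamma N$ for $t\le T$, w.o.p. Every height function vanishing at $y$ lies below this wedge, and $\gamma$ is arbitrary. Thus, for every fixed $\gamma'>0$, w.o.p.
\begin{equation}\label{eq-growth}
h_t\le h_0+t/4+\gamma'N\quad\mbox{for all initial states and all }t\le T .
\end{equation}

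{\em Step 2: a general initial state.} Let $y_m$ minimize $h_0^m$. Then $h_0(y_m)=p_H(y_m)$, and $y_m$ lies in facet $m$ of $p_H$. The interval
$$
J_m=(1-\gamma)y_m+\gamma N[x^*_m,x^*_{m-1}]
$$
has length $\gamma N/c$, lies in facet $m$ of $p_{H'}$, and is within $\gamma N$ of $y_m$. Take $\gamma'=\gamma/(20c)$. For $t\le T$, the function $\tilde h^m_t-H'_m-t/4$ is at most $\gamma'N+1$ on $J_m$, by \eqref{eq-growth}. It is at least $-CN^{2/3}$ everywhere, by Lemma~\ref{lem-comp}(ii) on $[0,N]$ and Lemma~\ref{lem-single}.

Now $\tilde h^m$ has slope at most $-1/2$ to the left of front $m$, and at least $1/2$ to the right of front $m-1$. So the middle third of $J_m$ stays in zone $m$ throughout $[0,T]$. By Lemma~\ref{lem-reg}, $\tilde h_T$ is w.o.p.\ regular. Also $|H_m(\tilde h_T)-H'_m-T/4|\le2\gamma'N$, so its corners lie in $NS_{\gamma/(2c)}$.

Apply Proposition~\ref{prop-strong} to $\tilde h$ from time $T=o(N^2)$. Its starting point $(H(\tilde h_T)-T/4)/N$ is within $5c\gamma$ of $H/N$ in each coordinate. Use \eqref{eq-raise} and the continuity of the flow, and let $\gamma\to0$. This proves the statement about heights. The statement about fronts follows from \eqref{eq-geom}. $\Box$

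\subsection{Proof of Theorem~\ref{th-fluct}}\label{sec-proof-fluct}

Statement (i) follows from Proposition~\ref{prop-strong}, since the coefficients of \eqref{eq-Z} depend continuously on $x(0)$.

For (ii), Theorem~\ref{th-flow} and Lemma~\ref{lem-reg} show that, for some $\kappa=\kappa(c)$ and any initial state,
\begin{equation}\label{eq-burn}
\pr\{h_{N^2}\mbox{ is regular and }X(h_{N^2})\in NS_\kappa\}=1-o(1).
\end{equation}
Apply Proposition~\ref{prop-strong} to the stationary process from time $N^2$, and consider a bounded interval of rescaled time starting at $\frac12\log^2N$. On it, $N|x(t)-x^*|\to0$. The coefficients of \eqref{eq-Z} converge exponentially to their values at $x^*$, and its drift is uniformly contracting. So on this interval $Z$ converges to the stationary solution of $dZ=F'(x^*)Z\,dt+\Sigma(x^*)\,dB$. By \eqref{eq-lin}, this solution has the stated covariance. $\Box$

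\section{Convergence to steady state}\label{sec-cutoff}

\subsection{Definitions and main result}

Let $d_N(t)$ be the total variation distance between the law of $Q(t)$ and the stationary distribution, maximized over initial states. The smallest eigenvalue of $\frac38c^2K$ and its unit eigenvector are
$$
\lambda=\tfrac32c^2\sin^2\frac{\pi}{2c},\qquad \mathbf e_m=\sqrt{2/c}\,\sin\frac{\pi m}c .
$$
For $t\ge1$, the vector $z=x(t)-x^*$ decays exponentially and satisfies $\dot z=-\frac38c^2Kz+O(|z|^2)$. Hence $|z|\le Ce^{-\lambda t}$, and variation of constants gives
\begin{equation}\label{eq-psi}
e^{\lambda t}(x(t)-x^*)\to\psi(x(0))\,\mathbf e
\end{equation}
uniformly on $S$, for a continuous function $\psi$.

The off-diagonal entries of $F'$ are non-negative, so the flow preserves the coordinatewise order. It also commutes with the reflection $x_m\mapsto1-x_{c-m}$. So the maximum of $|\psi|$ is $\psi_c:=\psi(1,\dots,1)$, which corresponds to the full state. From that point $z\ge0$ and $z\ne0$. The logarithmic derivative of $\langle\mathbf e,z\rangle$ is then $-\lambda+O(|z|)$, which shows that $\psi_c>0$. For $c=2$, solving \eqref{eq-flow} gives $\lambda=3$ and $\psi_2=\frac12e^{-1/2}$.

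\begin{thm}\label{th-cutoff}
For every $s\in\R$,
$$
\lim_{N\to\infty}d_N\Big(\frac{N^2\log N}{4\lambda}+sN^2\Big)=\erf\Big(\frac{\psi_c\,e^{-\lambda s}}{2\sqrt2\,\sigma_*}\Big).
$$
\end{thm}

For example, the two-floor system mixes at time $\frac1{12}N^2\log N+O(N^2)$. Proposition~\ref{prop-strong} can bring two copies within distance $N^{0.73}$ of each other. Lemma~\ref{lem-local} below will be used to bring them within $o(N^{1/2})$, and Lemma~\ref{lem-grad} then makes them equal.

\subsection{Auxiliary lemmas}

\begin{lem}\label{lem-local}
Let $0.6\le\theta\le0.73$ and $T_1=N^{2\theta+1/2+\eps}$. Let $u$ be a single-floor height function on an interval of length at least $\kappa N$, with $\osc u\le w:=2N^{1/2+\eps}$. For any integer $|k|\le N^\theta$, the laws at time $18T_1$ of the height processes started from $u$ and from $u+k$ are at total variation distance $o(1)$.
\end{lem}

{\em Proof.} Assume $k\ge1$ and let $q=\lfloor N^\theta/k\rfloor$. Start $q+1$ copies from $u+ik$, $0\le i\le q$. Couple them in the manner of \cite{Lac}: every pair (bond, height) has its own independent bell, and at each bond a copy uses the bell of its current height. This preserves the order of the copies. Copies $0$ and $q$ evolve independently until they first {\em touch}, that is, have equal heights at some bond.

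They touch by time $T_1$ with probability $1-o(1)$. Indeed, take two independent processes with these initial states, and observe their difference at one bond at the multiples of $T_1/p$, for a fixed $p$. Divide it by $T_1^{1/2}N^{-1/4}$, which is much larger than $N^\theta$. By Lemma~\ref{lem-gauss} and contraction, the result is asymptotically a non-degenerate centered Gaussian random walk from $0$. The probability that such a walk stays non-negative for $p$ steps tends to $0$ as $p\to\infty$.

By comparison with a stationary process, each copy w.o.p.\ keeps oscillation $O(w)$. So when the extreme copies touch, they are within $Cw$ of each other. At that time switch to common bells. By contraction and Lemma~\ref{lem-single}(iii), at time $2T_1$ copies $i+1$ and $i$ differ by a constant integer $k_i\ge0$, and $\sum_ik_i\le Cw$.

Choose $i\in\{0,\dots,q-1\}$ uniformly and independently, and subtract $ik$ from copies $i$ and $i+1$. This is a coupling of the processes started from $u$ and $u+k$. By Markov's inequality, with probability $1-o(1)$ their difference at time $2T_1$ is a constant of size at most $N^\eps w/q\le kN^{-0.09}$. Their oscillation is again at most $w$, by Lemma~\ref{lem-single}(ii),(iii). After nine such rounds the difference is an integer smaller than $1$, hence zero. $\Box$

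Let $P_t$ be the semigroup of the multi-floor height process and $\mathcal L$ its (bounded) generator.

\begin{lem}\label{lem-grad}
For any height functions $h\le\bar h$ and any $0<s<t$,
$$
\|P_t(h,\cdot)-P_t(\bar h,\cdot)\|_{TV}\le s\sqrt{\frac{N+1}{t-s}}+\pr_h\{h_s\not\ge\bar h\}.
$$
\end{lem}

The proof adapts the reverse Poincar\'e argument of Bakry--\'Emery theory \cite{BGL} to an $\ell^1$ gradient. The structure it uses is known in the theory of discrete-event systems as non-interruption and permutability \cite{GY}. The lemma plays a role similar to that of the time shift in \cite{SS}.

{\em Proof.} Let $\mathcal E(h)=\{n~|~Q_n>Q_{n+1}\}$, and let $\delta_n$ be the indicator of bond $n$. For a bounded function $g$ and $n\in\mathcal E(h)$, put
$$
\nabla_ng(h)=\omega_n[g(h+\delta_n)-g(h)],\qquad |\nabla g|(h)=\sum_{n\in\mathcal E(h)}|\nabla_ng(h)| .
$$
A move across bond $n$ does not decrease $Q_k-Q_{k+1}$ for any $k\ne n$. So $\mathcal E(h+\delta_n)$ is the disjoint union of $\mathcal E(h)\setminus\{n\}$ and a set $\mathcal N(h,n)$. Since mixed second differences are symmetric,
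$$
\nabla_n\mathcal Lg(h)=\sum_{k\in\mathcal E(h)\setminus\{n\}}\omega_k\big[\nabla_ng(h+\delta_k)-\nabla_ng(h)\big]
+\omega_n\Big[\sum_{k\in\mathcal N(h,n)}\nabla_kg(h+\delta_n)-\nabla_ng(h)\Big].
$$
On the right, only $\nabla_ng(h)$ itself has a negative coefficient. So for $g_t=P_tg$ and a.e.\ $t$, the derivative $\partial_t|\nabla_ng_t(h)|$ is bounded by the same expression with every gradient replaced by its absolute value. Summing over $n\in\mathcal E(h)$ gives $\partial_t|\nabla g_t|\le\mathcal L|\nabla g_t|$. Therefore
$$
|\nabla P_tg|\le P_t|\nabla g| .
$$
Let $\Gamma g=\sum_{n\in\mathcal E}(\nabla_ng)^2/\omega_n$, so that $|\nabla g|^2\le(N+1)\Gamma g$. For $0\le g\le1$, Jensen's inequality now gives
\begin{equation}\label{eq-rp}
1\ge P_t(g^2)-(P_tg)^2=\int_0^tP_\tau\Gamma(P_{t-\tau}g)\,d\tau\ge\frac t{N+1}\,|\nabla P_tg|^2 .
\end{equation}

Define $\mathsf Rg(h')=g(h'\vee\bar h)$, and let $\mathsf T_n$ be the effect of a ring of bell $n$. By monotonicity,
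$$
h'\vee\bar h\le(\mathsf T_nh')\vee\bar h\le\mathsf T_n(h'\vee\bar h).
$$
The outer terms differ by at most $\delta_n$, so the middle term equals one of them. Hence
$$
|(\mathcal L\mathsf R-\mathsf R\mathcal L)g|(h')=\Big|\sum_n\omega_n\big[g((\mathsf T_nh')\vee\bar h)-g(\mathsf T_n(h'\vee\bar h))\big]\Big|\le|\nabla g|(h'\vee\bar h).
$$
For $0\le g\le1$ consider $\Psi(\tau)=P_\tau\mathsf RP_{t-\tau}g(h)$. By the last bound and \eqref{eq-rp}, $|\Psi'|\le\sqrt{(N+1)/(t-s)}$ on $[0,s]$. Finally, $\Psi(0)=P_tg(\bar h)$ and $|\Psi(s)-P_tg(h)|\le\pr_h\{h_s\not\ge\bar h\}$. $\Box$

\begin{lem}\label{lem-merge}
Let $h,h'$ be regular, with corners within $N^{0.755}$ of $Nx^*$ and with $\|h-h'\|\le N^{0.73}$. Then $\|P_t(h,\cdot)-P_t(h',\cdot)\|_{TV}=o(1)$ for $t=N^{1.99}$.
\end{lem}

{\em Proof.} We first run three stages, with $\theta=0.73$, $0.695$ and $0.6$. A stage starts from regular $h,h'$ with $\|h-h'\|\le N^\theta$ and corners within $CN^{0.755}$ of $Nx^*$. It lasts for a time $T=N^{2\theta+1/2+2\eps}$. Lemmas~\ref{lem-conf}(b) and \ref{lem-dec} apply to both copies, with the same $H=H(h)$, horizon $2T$ and $r=N^{\theta+4\eps}$. Thus
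$$
M=N^{\theta+5\eps},\qquad R\le C(N^{\theta/2+4\eps}+N^{3\theta-3/2+7\eps}).
$$
Use the same bells and auxiliary initial configurations until time $t_*$. At that time the single-floor heights $u^m$ of the two copies differ by constant integers of size at most $N^\theta$. Afterwards the floors evolve independently. By Lemma~\ref{lem-local}, the two laws of $(u^1_T,\dots,u^c_T)$ are at total variation distance $o(1)$. So we can couple the two copies at time $T$ in such a way that these vectors agree with probability $1-o(1)$.

By Lemmas~\ref{lem-conf} and \ref{lem-reg}, both states are again regular, and their corners have moved by $O(M)$. By Lemma~\ref{lem-dec}(i), $\|h_T-h'_T\|\le N^\eps R+N^{0.55}$ with probability $1-o(1)$. This is less than $N^{0.695}$ after the first stage, and less than $N^{0.6}$ after the second.

In the third stage Lemma~\ref{lem-dec}(ii) applies. Since $\hat h_T=\hat h'_T$, we get $\|h_T-h'_T\|\le2N^{0.47}$ with probability $1-o(1)$. Let $s=N^{0.48}$. By Lemma~\ref{lem-single}(ii), $\hat h_{T+s}\ge\hat h_T+s/5$ w.o.p. Using Lemma~\ref{lem-dec}(ii) at times $T$ and $T+s$, we see that
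$$
\pr\{h_{T+s}\ge h_T+2N^{0.47}~|~h_T\}\to1
$$
in probability, and likewise for $h'$. Apply Lemma~\ref{lem-grad} to each of $h_T$ and $h'_T$, with $\bar h=h_T\vee h'_T$ and $t=N^{1.98}$. The first term in its bound is $O(N^{-0.01})$, and the second tends to $0$ in probability. The total time used is less than $N^{1.99}$. $\Box$

\subsection{Proof of Theorem~\ref{th-cutoff}}

Let $t_N=N^2(\frac{\log N}{4\lambda}+s)$. Take any sequence of initial states with $X(h_0)/N\to x(0)\in S$. Let $\nu$ and $\nu_0$ be the normal laws with covariance $\sigma_*^2\,\mathrm{Id}$ and with means $\psi(x(0))e^{-\lambda s}\mathbf e$ and $0$, respectively. We show that the distance of $Q(t_N)$ from the stationary distribution tends to
$$
\|\nu-\nu_0\|_{TV}=\erf\big(|\psi(x(0))|e^{-\lambda s}/(2\sqrt2\sigma_*)\big).
$$
The theorem then follows, because $S$ is compact and the full state attains $\max|\psi|$.

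Let $t'$ be either $t_N$ or $t_N-N^{1.99}$. By Theorem~\ref{th-flow}, $X(h_{N^2})/N\to x(1)$ in probability, and $\psi(x(1))=e^{-\lambda}\psi(x(0))$. By \eqref{eq-burn} we may apply Proposition~\ref{prop-strong} from time $N^2$. With probability $1-o(1)$, it gives
\begin{equation}\label{eq-final}
A(t')=Nx^*+N^{3/4}\mathcal Z+O(N^{0.725}),
\end{equation}
where $\mathcal Z$ is normal conditionally on $h_{N^2}$. By \eqref{eq-psi} and \eqref{eq-lin}, its conditional mean and covariance tend to those of $\nu$. So the law of $\mathcal Z$ tends to $\nu$ in total variation. The proof of Theorem~\ref{th-fluct}(ii) gives the same representation for a stationary state, with $\nu_0$ in place of $\nu$. By Lemma~\ref{lem-reg}, both states are regular with probability $1-o(1)$.

For the lower bound take $t'=t_N$, and test $N^{-3/4}(A-Nx^*)$ on the half-space that best separates $\nu$ from $\nu_0$.

For the upper bound take $t'=t_N-N^{1.99}$, and couple the state with a stationary one so that the two variables $\mathcal Z$ are coupled maximally. They agree with probability $1-\|\nu-\nu_0\|_{TV}-o(1)$. Outside an event of probability $o(1)$, \eqref{eq-final} and \eqref{eq-geom} then show that the corners of the two states differ by $O(N^{0.725})$ and are within $N^{0.755}$ of $Nx^*$. After adding an integer to one of the height functions, their distance is at most $N^{0.73}$. By Lemma~\ref{lem-merge}, they can be coupled to agree at time $t_N$ with probability $1-o(1)$. $\Box$

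\section{Discussion and future research directions}\label{sec-discussion}

Theorem~\ref{th-fluct} agrees with the width $N^{3/4}$ reported in \cite{SLSM}. That paper also proposes a relaxation time $N^{9/4}$, which is what one gets by continuing the initial $t^{1/3}$ growth of the width up to $N^{3/4}$. In the multi-floor TASEP the fronts relax on the scale $N^2$. The reason is that each zone equilibrates in time about $N^{3/2}$, after which its current fluctuates diffusively. We prove nothing about the model of \cite{SLSM}, and it would be interesting to know whether it has the same crossover.

Our results do not cover $\min(\alpha,\beta)\le1/2$. There, by \cite{BS}, flux $1/4$ can still be reached with several floors confined to a boundary layer. Away from the thresholds of \cite{BS} we expect the three theorems to have analogs for the large zones. Our method would need a version of Lemma~\ref{lem-single} for a zone fed by such a layer.

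Two other regimes are left open. One is the motion of a front on time scales up to $N^{3/2}$, where Kardar--Parisi--Zhang statistics should appear. The other is a number of floors growing with $N$. Since $\lambda\to3\pi^2/8$ as $c\to\infty$, for slowly growing $c$ one expects the queue profile to follow the heat equation with diffusion coefficient $3/8$.

\end{document}
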